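# Homological Mirror Symmetry and Plane Curve Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a toric Landau–Ginzburg orbifold to the Puiseux expansions of an arbitrary isolated plane curve singularity, and prove that its category of graded matrix factorizations is equivalent to the derived directed Fukaya category of the singularity. The singularity need not be weighted homogeneous, Newton nondegenerate, or irreducible.

## 1. Introduction

In [Se1], Seidel associated with an isolated hypersurface singularity $f$ an $A_\infty$-category whose objects form a distinguished basis of vanishing cycles. Its derived category $\mathcal F(f)$ categorifies the Milnor lattice. Homological mirror symmetry [Ko] asks for a description of $\mathcal F(f)$ in terms of algebraic geometry.

Ueda [U] found such a description for the simple elliptic singularities $x^4+y^4$ and $x^3+y^6$, by passing through graded singularity categories. Mirrors have since been found for Brieskorn–Pham singularities [FU], for cusp singularities [Ke], and for all invertible polynomials in two variables [HS, Ha]; see also [PV] for chain polynomials. In all these cases $f$ has very few monomials, and the mirror is read off from their exponents.

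Most plane curve singularities are not of this kind. For example, a branch with two Puiseux pairs is Newton degenerate in every coordinate system. In this paper we construct a mirror for every plane curve singularity. All categories are $\mathbb Z$-graded and linear over $\mathbb C$.

We begin with the singularity. Choose coordinates so that $x=0$ is transverse to $f=0$. As $x$ runs around a small circle, the roots of $f(x,\cdot)$ trace a braid whose closure is the link of $f$. This braid is an iterated cable [EN], which we encode as follows.

**Definition 1.1.** A *tree* $\mathfrak t$, its number of strands $m(\mathfrak t)$, and its slope $s(\mathfrak t)$ are defined recursively. The symbol $\bullet$ is a tree with $m=1$ and $s=\infty$. We also put $m(\emptyset)=0$ and $s(\emptyset)=\infty$. Any other tree is a quadruple $\mathfrak t=(n,q;\mathfrak a,\mathfrak b)$ such that

- $n$ and $q$ are coprime positive integers,
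- $\mathfrak a$ is a tree with $s(\mathfrak a)\ge q$,
- $\mathfrak b$ is a tree with $s(\mathfrak b)\ge q/n$, or else $\mathfrak b=\emptyset$ and $n\ge2$.

We put $m(\mathfrak t)=n\,m(\mathfrak a)+m(\mathfrak b)$ and $s(\mathfrak t)=q/n$. The *nodes* of $\mathfrak t$ are its root and the nodes of $\mathfrak a$ and $\mathfrak b$. The tree $\bullet$ has no node.

A tree determines a conjugacy class $\mathrm{Br}(\mathfrak t)$ in the braid group $B_{m(\mathfrak t)}$. Place small discs at the $n$-th roots of unity and rotate their centres by $2\pi q/n$. Insert $\mathrm{Br}(\mathfrak a)$ into the closed tube which they sweep out, and insert $\mathrm{Br}(\mathfrak b)$ into a tube around the origin. We call $\mathfrak t$ a *tree of $f$* if $\mathrm{Br}(\mathfrak t)$ contains the braid of $f$. One reads such a tree from the Puiseux expansions (Lemma 3.1).

We turn to the mirror. Take one variable $w$, and three variables $a_v,b_v,c_v$ for each node $v$. We define a monomial $M_{\mathfrak t}$, a polynomial $R_{\mathfrak t}$, and positive integers $k_v(\mathfrak t)$ and $e_v(\mathfrak t)$, starting from $M_\bullet=w$, $M_\emptyset=1$ and $R_\bullet=R_\emptyset=0$.

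Let $\mathfrak t=(n,q;\mathfrak a,\mathfrak b)$, and write $a,b,c$ for the variables of the root. At the root put $(k,e)=(n,q)$, and on $\mathfrak b$ keep $(k_v,e_v)$ unchanged. For $v\in\mathfrak a$ put
$$
k_v(\mathfrak t)=n\,k_v(\mathfrak a)-g_v,\qquad
e_v(\mathfrak t)=\frac{e_v(\mathfrak a)+q\bigl((n-1)k_v(\mathfrak a)-g_v\bigr)}{n},
\tag{1}
$$
where $g_v\in\{0,\dots,n-1\}$ is the unique choice making $e_v(\mathfrak t)$ an integer. Finally put
$$
M_{\mathfrak t}=b^nM_{\mathfrak b}\prod_{v\in\mathfrak a}c_v^{g_v},\qquad
R_{\mathfrak t}=R_{\mathfrak a}+R_{\mathfrak b}+a\,(bc-M_{\mathfrak a}).
$$

Write $\mathfrak t(v)$ for the subtree with root $v$, and $\mathfrak a(v),\mathfrak b(v)$ for its two branches. For $v'\ne v$, the variable of $v'$ *pointing to $v$* is $a_{v'}$ if $v\in\mathfrak a(v')$, is $b_{v'}$ if $v\in\mathfrak b(v')$, and is $c_{v'}$ otherwise. Let $U_v$ be the open set on which all variables pointing to $v$ are nonzero, and put $U_{\mathfrak t}=\bigcup_vU_v$.

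**Definition 1.2.** The *mirror* of $\mathfrak t\neq\bullet$ is the stack $Y_{\mathfrak t}=[U_{\mathfrak t}/G]$ with the potential
$$
W_{\mathfrak t}=M_{\mathfrak t}+R_{\mathfrak t}+\prod_vc_v^{e_v(\mathfrak t)},
$$
where $G$ is the group of diagonal matrices preserving $W_{\mathfrak t}$. We write $\mathrm{MF}(Y_{\mathfrak t},W_{\mathfrak t})$ for the idempotent-complete category of matrix factorizations of $W_{\mathfrak t}$ on $U_{\mathfrak t}$, equivariant under all diagonal matrices which rescale $W_{\mathfrak t}$.

Our main result is the following.

**Theorem 1.3.** *Let $f\in\mathbb C\{x,y\}$ have an isolated singularity at the origin, and let $\mathfrak t$ be a tree of $f$. Then $Y_{\mathfrak t}$ is a smooth separated toric Deligne–Mumford stack with quasi-projective coarse space, and there is an equivalence*
$$
\mathcal F(f)\cong\mathrm{MF}(Y_{\mathfrak t},W_{\mathfrak t})
$$
*of triangulated categories.*

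Adding squares of new variables does not change $\mathcal F$ [Se3]. Hence every isolated hypersurface singularity of corank at most two has a mirror, in any dimension.

For coprime $n$ and $q$, the tree $(n,q;\bullet,\emptyset)$ of $y^n-x^q$ gives $W=b^n+c^q+a(bc-w)$. This is the usual Fermat mirror up to Knörrer periodicity. The curve $f=(y^2-x^3)^2-x^5y$ has the tree $(2,3;(2,7;\bullet,\emptyset),\emptyset)$, which gives
$$
W=b^2c'+a(bc-b'^2)+a'(b'c'-w)+c^3c'^5
\quad\text{on}\quad\{(a,c')\ne0\}/\mathbb C^\times .
$$
Here $(a,b,c,a',b',c',w)$ have weights $(26,-6,-20,1,-13,12,-1)$. Transposing the exponent matrix of $W$ yields the monomials of
$$
z'+t(z-y^2+x^3)+t'(z'-z^2+x^5y),
$$
which is a stabilization of $f$.

This is the origin of Definition 1.2. It applies the transposition rule of Berglund–Hübsch [BH] and Clarke [Cl] to equations of splice type [NW]. Similar stabilizations of irreducible curves were studied by Stevens [St]. The proof does not use this interpretation.

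The two sides are compared through the category $T_m\cong D^b(A_{m-1})$ of graded matrix factorizations of $w^m$. Up to shift, its indecomposable objects $E$ are the chords of an $m$-gon, so they give half twists $\sigma_E\in B_m$. Let $\delta\in B_m$ be the rotation of the polygon by $2\pi/m$. For indecomposable objects $E_1,\dots,E_\mu$, let $\mathcal A(E_1,\dots,E_\mu)$ be the derived category of the directed DG subcategory of $T_m$ on this sequence. Thus one keeps the identities and the complexes $\hom(E_i,E_j)$ for $i<j$.

**Theorem 1.4.** *Let $\mathfrak t$ be a tree of $f$, and put $m=m(\mathfrak t)$. There are indecomposable objects $E_1,\dots,E_\mu$ of $T_m$ such that $\delta\sigma_{E_1}\cdots\sigma_{E_\mu}\in\mathrm{Br}(\mathfrak t)$ and*
$$
\mathrm{MF}(Y_{\mathfrak t},W_{\mathfrak t})\cong\mathcal A(E_1,\dots,E_\mu).
$$

**Theorem 1.5.** *If the closure of $\delta\sigma_{E_1}\cdots\sigma_{E_\mu}$ is the link of $f$, then $\mathcal F(f)\cong\mathcal A(E_1,\dots,E_\mu)$.*

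Theorem 1.3 follows from these two theorems and Proposition 3.4. For Theorem 1.4, we first drop the last monomial of $W_{\mathfrak t}$. The resulting category has an infinite periodic exceptional collection, one period of which spells a braid. The main point is that *a wall-crossing in geometric invariant theory acts on this braid as a cabling*. We then restore the last monomial by an argument modelled on Orlov's [Or].

Wall-crossings were used to construct exceptional collections for invertible polynomials by Favero, Kaplan and Kelly [FKK]. The idea of computing vanishing cycles from those of a hyperplane section, which lies behind Theorem 1.5, is due to Gabrielov [Ga] and was used for Fukaya categories in [FU].

## 2. Generalities on matrix factorizations and braids

This section collects the known facts which we use. In a semiorthogonal decomposition or an exceptional collection, there are no morphisms from right to left.

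Let a finitely generated abelian group $L$ grade the coordinates of an affine space. Let $U$ be an open subset invariant under the dual group, and let $W\neq0$ be homogeneous of non-torsion degree $\chi$. We write $\mathrm{MF}(U,L,W)$ for the idempotent completion of the absolute derived category of coherent $L$-graded factorizations. Twists are denoted by $X(\lambda)$, and $(\chi)=[2]$. See [EP, BFK, Hi] for the following.

**(M1)** Objects are supported on the critical locus. The space $\mathrm{Hom}^*(X,X')$ is computed by the hypercohomology of a complex whose cohomology sheaves are coherent and supported on $\operatorname{supp}X\cap\operatorname{supp}X'$. Thus excision and Mayer–Vietoris sequences are available. The category of an invariant open subset $U'\subset U$ is the idempotent completion of the quotient by the objects supported on $U\setminus U'$.

**(M2)** Adding two variables $s,t$ and the term $st$ does not change the category (Knörrer periodicity).

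**(M3)** Coordinates which are invertible on $U$ and have linearly independent degrees may be set equal to nonzero constants, if one divides $L$ by their degrees.

The equivalences in (M2) and (M3) commute with twists and with restriction to open subsets.

Put $T_m=\mathrm{MF}(\mathbb A^1,\mathbb Z,w^m)$, so that $T_1=0$, and put $T_0=0$. The object $\mathbb C[w]/(w^j)(r)$ corresponds to the chord joining the vertices $r$ and $r-j$ of an $m$-gon. Sections 2–5 are valid for either order of composing braids, and we fix the order in Section 6. For a suitable direction of numbering the vertices, the following hold [BKL1, Be, IT].

**(B1)** The positive half twists $\sigma_E$ generate the Birman–Ko–Lee monoid $B_m^+\subset B_m$. Its defining relations are $\sigma_E\sigma_F=\sigma_{E'}\sigma_{F'}$, where $(E,F)$ and $(E',F')$ are exceptional pairs generating the same subcategory.

**(B2)** A thick subcategory $S\subset T_m$ consists of the chords of a family of disjoint subpolygons. It is an orthogonal sum with one summand $T_j$ for each $j$-gon. Every autoequivalence of $T_j$ acts on chords by a rotation. The category $S$ has a full exceptional collection, and the product $\delta_S$ of its half twists does not depend on the collection. One has $\delta_{T_m}=\delta$, and the positive words for $\delta$ are exactly the full exceptional collections of $T_m$.

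**(B3)** One has $\sigma_{E(1)}=\delta^{-1}\sigma_E\delta$, since $(1)$ is the inverse Serre functor up to shift. The element $\delta^m$ is the full twist.

We need two further results on braids.

**(B4)** If $\beta\in B_m^+$ has a conjugate in $\delta B_m^+$, then any positive word for $\beta$ can be changed into a word beginning with a word for $\delta$, using the relations (B1) and cyclic permutations. This is the cycling theorem [BKL1], [BKL2, Theorem 1].

**(B5)** Suppose that a braid permutes a family of disjoint discs which together contain all marked points. Collapsing the discs gives its *exterior braid*. For an orbit of $n$ discs, its *interior braid* is obtained from the $n$-th power by deleting all strands outside one of these discs. The conjugacy class of the braid is determined by that of the exterior braid, with the orbits labelled by the conjugacy classes of the interior braids. An $n$-th root of the full twist on $n$ or $n+1$ strands is conjugate to the rotation by $2\pi/n$; in the second case one strand is at the centre [GM].

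## 3. Trees and their mirrors

In this section we construct trees of $f$ and establish the basic properties of $Y_{\mathfrak t}$.

**Lemma 3.1.** *Every isolated plane curve singularity has a tree, and its braid has a conjugate in $\delta B_m^+$.*

*Proof.* Let $\mathcal R$ be a finite nonempty Galois-invariant set of convergent Puiseux series of positive order. We show by induction on $|\mathcal R|$ that its braid lies in some $\mathrm{Br}(\mathfrak t)$, where $s(\mathfrak t)$ is the least order of a difference of two elements. For $|\mathcal R|=1$ take $\bullet$.

Otherwise subtract the mean, and let $q/n$ be the least order of an element, in lowest terms. This is also the least order of a difference. The set of coefficients of $x^{q/n}$ is invariant under the group $\mu_n$ of $n$-th roots of unity. Choose such a coefficient $\kappa$ of maximal modulus. Moving the orbit $\mu_n\kappa$ radially outwards does not change the braid, so we may assume that all other coefficients are much smaller.

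Apply the induction hypothesis to the series $y-\kappa x^{q/n}$, where $y\in\mathcal R$ has coefficient $\kappa$, regarded as Puiseux series in $x^{1/n}$. This gives $\mathfrak a$. The series whose coefficient is not in $\mu_n\kappa$ give $\mathfrak b$, and such series exist if $n=1$. Then $(n,q;\mathfrak a,\mathfrak b)$ is the required tree.

A cable of a positive braid with positive interior braids is positive. Hence every $\mathrm{Br}(\mathfrak t)$ meets $B_m^+$. Dividing the roots of $f$ by $x$ removes one full twist from the braid. The resulting series fall into clusters according to their constant terms, and each cluster has a positive braid up to conjugacy. So the braid of $f$ has a conjugate in $\delta^mB_m^+$. ∎

Fix a tree $\mathfrak t$ with $\nu$ nodes and $m$ strands. Put
$$
V=V_{\mathfrak t}=M_{\mathfrak t}+R_{\mathfrak t},\qquad u=u_{\mathfrak t}=\prod_vc_v^{e_v(\mathfrak t)},\qquad U=U_{\mathfrak t},
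$$
so that $W_{\mathfrak t}=V+u$. For $\mathfrak t=\bullet$ we take $U=\mathbb A^1$.

Let $L=L_{\mathfrak t}$ be the universal grading group for which $V$ is homogeneous, and let $\chi$ be the degree of $V$. The degree of a monomial $z$ is written $\vec z$. The defining relations are
$$
\vec a_v=\chi-\vec M_{\mathfrak a(v)},\qquad
\vec b_v=\vec M_{\mathfrak a(v)}-\vec c_v,\qquad
\chi=\vec M_{\mathfrak t}.
$$
Hence $L$ is free on $\vec w$ and the $\vec c_v$. By induction, every subtree $\mathfrak s$ satisfies
$$
\vec M_{\mathfrak s}=m(\mathfrak s)\,\vec w-\sum_{v\in\mathfrak s}k_v(\mathfrak s)\,\vec c_v .
\tag{2}
$$
Let $r(\lambda)$ be the coefficient of $\vec w$ in $\lambda\in L$. The character group of $G$ is $L/(\chi,\vec u)$, and
$$
\mathrm{MF}(Y_{\mathfrak t},W_{\mathfrak t})=\mathrm{MF}\bigl(U,\ L/(\vec u-\chi),\ V+u\bigr).
$$

**Lemma 3.2.** *Let $\mathfrak s$ be a subtree. Consider an invariant open set on which the $c_v$ with $v\in\mathfrak s$ are invertible and the $a_v,b_v$ with $v\in\mathfrak s$ are unconstrained. The category of factorizations of $V$ is unchanged if one deletes these $a_v,b_v$, replaces $R_{\mathfrak s}$ by $0$, and replaces $M_{\mathfrak s}$ by $w^{m(\mathfrak s)}\prod c_v^{-k_v(\mathfrak s)}$.*

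*Proof.* The functions $b_v'=b_vc_v-M_{\mathfrak a(v)}$ can replace the $b_v$ as coordinates, and $R_{\mathfrak s}=\sum a_vb_v'$. Modulo the $b'_v$, the monomial $M_{\mathfrak s}$ equals the stated one. The rest of $V$ involves the variables to be deleted only through $M_{\mathfrak s}$. Absorb all multiples of the $b_v'$ by translating the $a_v$, and apply (M2). ∎

We say that we *eliminate* $\mathfrak s$ when we apply this lemma and then set $c_v=1$ for $v\in\mathfrak s$ by (M3).

Let $P(v)$ be the set consisting of a node $v$ and its ancestors.

**Lemma 3.3.** *For each node $v$ there is a unique linear map $d_v:L\to\mathbb Q$ with $d_v(\vec w)=1$ which vanishes on $\chi$ and on the variables pointing to $v$. One has $d_v(\vec u)>0$. Every variable on which $d_v$ is positive is either $w$, or $c_{v'}$ with $v'\in P(v)$, or $b_{v'}$ with $v'\notin P(v)$.*

*Proof.* The vanishing conditions are equivalent to
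$$
d_v(\vec c_{v'})=0\quad(v'\notin P(v)),\qquad d_v(\vec M_{\mathfrak t(v')})=0\quad(v'\in P(v)).
$$
By (2), these determine $d_v(\vec c_{v'})$ successively as $v'$ runs from $v$ to the root. Each $d_v(\vec M_{\mathfrak s})$ is $0$ or $m(\mathfrak s)$, so $d_v(\vec a_{v'})\le0$ for all $v'$.

Now let $v'$ run from $v$ to the root. Inductively, all factors of $M_{\mathfrak t(v')}$ in its recursive definition other than the power of $b_{v'}$ have nonnegative degree. Hence $d_v(\vec b_{v'})\le0$, and
$$
d_v(\vec c_{v'})=d_v(\vec M_{\mathfrak a(v')})-d_v(\vec b_{v'})\ge0 .
$$
This inequality is strict for $v'=v$. ∎

**Proposition 3.4.** *The stack $Y_{\mathfrak t}$ is a smooth separated toric Deligne–Mumford stack of dimension $2\nu+2$ with quasi-projective coarse space.*

*Proof.* The group $G$ has dimension $\nu-1$. By Lemma 3.3, the $\nu-1$ variables pointing to $v$ give a basis of its rational characters. So $G$ has finite stabilizers on $U_v$. Let $C_v\subset(L/\chi)_{\mathbb R}$ be the cone spanned by these variables.

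For a subtree $\mathfrak s=\mathfrak t(v')$ we have $-\vec M_{\mathfrak s}\in C_v+\mathbb R\vec w$. If $v\notin\mathfrak s$, this follows from (2). If $v\in\mathfrak s$, it holds because some monomial of $V$ is $M_{\mathfrak s}$ times a product of variables pointing to $v$. Each variable pointing to $v$ occurs in one of these expressions. Therefore
$$
\theta=-\sum_{v'}\vec M_{\mathfrak t(v')}\in\operatorname{relint}C_v+\mathbb R\vec w\qquad\text{for all }v.
$$

By (1), we have modulo $\vec w$
$$
\vec u_{\mathfrak t}+\tfrac qn\vec M_{\mathfrak t}\equiv\tfrac1n\bigl(\vec u_{\mathfrak a}+q\vec M_{\mathfrak a}\bigr)+\bigl(\vec u_{\mathfrak b}+\tfrac qn\vec M_{\mathfrak b}\bigr).
$$
By induction and the slope inequalities, the left side is congruent to a nonnegative combination of the $-\vec M_{\mathfrak s}$. The same then holds for $\vec u$. Thus $\vec u-d_v(\vec u)\vec w\in C_v$, and so $-\vec w$ lies in $C_v$ modulo $\vec u$.

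It follows that for $K\gg0$ the character $\theta-K\vec w$ of $G$ is interior to the images of all the $C_v$. Hence $U$ is an open subset of the stable locus for this character. ∎

## 4. Periodic exceptional collections

In this section we study $\mathcal B_{\mathfrak t}=\mathrm{MF}(U,L,V)$. Let $U^\circ\subset U$ be the set on which all $c_v$ are nonzero. Restricting to $U^\circ$ and eliminating $\mathfrak t$ gives a DG functor
$$
\rho:\mathcal B_{\mathfrak t}\to T_m,\qquad \rho(X(\lambda))=\rho(X)(r(\lambda)).
$$

**Definition 4.1.** A *$\lambda$-periodic collection* is an exceptional collection $(E_i)_{i\in\mathbb Z}$ generating $\mathcal B_{\mathfrak t}$ such that

1. $E_{i+\ell}=E_i(\lambda)$ for some $\ell>0$ and all $i$, and
2. $\rho$ is bijective on $\mathrm{Hom}^*(E_i,E_j)$ for $i\le j$.

Its *braid* is $\sigma_{\rho E_1}\cdots\sigma_{\rho E_\ell}\,\delta^{-r(\lambda)}\in B_m$. For $\mathcal B_\bullet=0$ we allow the empty collection.

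By (B3), shifting the numbering conjugates the braid.

**Proposition 4.2.** *For every integer $A\ge0$, the category $\mathcal B_{\mathfrak t}$ has a $(\vec u+A\vec w)$-periodic collection whose braid lies in $\mathrm{Br}(\mathfrak t)$.*

*Proof.* We use induction, the case of $\bullet$ being trivial. Let $\mathfrak t=(n,q;\mathfrak a,\mathfrak b)$ have root $o$. Put
$$
j=m(\mathfrak a),\qquad j'=m(\mathfrak b),\qquad\lambda=\vec u+A\vec w .
$$
The closed subset $Z=\{a=b=0\}$ of $U$ is contained in $U_o$.

*Step 1: the chart $U_o$.* Eliminating $\mathfrak a$ and $\mathfrak b$ identifies the category of $U_o$ with
$$
\mathcal C=\mathrm{MF}\bigl(\mathbb A^4,\ \bar L,\ a(bc-w^j)+b^nw^{j'}\bigr),
$$
where $\bar L=\mathbb Z\vec w\oplus\mathbb Z\vec c$ and $\chi=m\vec w-n\vec c$. Define $\deg:\bar L\to\mathbb Z$ by
$$
\deg(\vec w,\vec c,\vec a,\vec b)=(n,\ m,\ -nj,\ -j').
$$
It vanishes on $\chi$. The positive weights add up to $m+n$ and the negative weights to $-m$.

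The semistable locus $\{(w,c)\ne0\}$ has no critical point with $c=0$, so its category is $T_m$. The other semistable locus is $\{(a,b)\ne0\}$, and we call its category $F$. If $j'=0$, this locus should be $\{a\neq0\}$, but the two sets contain the same critical points. In that case the fixed locus is the $b$-line with potential $b^n$.

For an interval $I$, let $\mathcal C_I$ be the thick subcategory generated by factorizations whose terms are sums of $\mathcal O(\kappa)$ with $\deg\kappa\in I$. Put $G_d=\mathcal C_{(d,d+m]}$. Let $S_d\subset\mathcal C_{[d,d+m]}$ be generated by the objects $\mathcal O/(a,b)(\kappa)$ with $\deg\kappa=d$. The window theorem ([BFK, §3]; see also [Sg, HL]) takes the following form here.

**(W1)** Let $X\in\mathcal C_I$ and $X'\in\mathcal C_J$. Restriction to $F$ is bijective on $\mathrm{Hom}^*(X,X')$ if $\max J-\min I<m$. Restriction to $T_m$ is bijective on it if $\max I-\min J<m+n$. The restrictions give equivalences $G_d\cong F$ and $\mathcal C_{(d,d+m+n]}\cong T_m$.

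The two bounds come from the local cohomology of $\mathcal O$ along the two unstable loci, which lies in weights $\ge m$ and $\le-(m+n)$ respectively.

**(W2)** The $S_d$ generate the objects supported on $\{a=b=0\}$, and
$$
\mathcal C_{[d,d+m]}=\langle G_{d-1},S_d\rangle=\langle S_d,G_d\rangle,\qquad
\mathcal C_{(d,d+m+n]}=\langle G_d,S_{d+1},\dots,S_{d+n}\rangle,
$$
$$
\mathcal C=\langle\dots,S_{d-1},S_d,G_d,S_{d+1},\dots\rangle .
$$

In particular $S_d$ embeds in $T_m$, so it has a full exceptional collection by (B2).

By excision we regard the $S_d$ as subcategories of $\mathcal B_{\mathfrak t}$ supported on $Z$. Morphisms to and from them are computed on $U_o$. Let $\widetilde G_d\subset\mathcal B_{\mathfrak t}$ consist of the objects whose restriction to $U_o$ lies in $G_d$. The last decomposition in (W2) then lifts to
$$
\mathcal B_{\mathfrak t}=\langle\dots,S_{d-1},S_d,\widetilde G_d,S_{d+1},\dots\rangle,
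\tag{3}
$$
and restriction identifies $\widetilde G_d$ with the category of $U\setminus Z$.

*Step 2: the complement of $Z$.* We have $U\setminus Z=U^a\cup U^b$, where
$$
U^a=\{a\ne0,\ c_v\ne0\ (v\in\mathfrak b)\}\times U_{\mathfrak a},\qquad
U^b=\{b\ne0,\ c_v\ne0\ (v\in\mathfrak a)\}\times U_{\mathfrak b}.
$$
Here $U_\emptyset$ is the $w$-line. Since $\partial V/\partial c=ab$, there is no critical point in $U^a\cap U^b$. So the category of $U\setminus Z$ is the orthogonal sum of those of $U^a$ and $U^b$.

On $U^b$, eliminate $\mathfrak a$, apply (M2) to $a$ and $bc-w^j$, and set $b=1$. The result is $\mathcal B_{\mathfrak b}$, or zero if $\mathfrak b=\emptyset$. Here $\vec c=j\vec w$, so $\lambda$ acts as
$$
\lambda_{\mathfrak b}=\vec u_{\mathfrak b}+(A+qj)\vec w .
$$

On $U^a$, eliminating $\mathfrak b$ turns $V$ into
$$
b\Bigl(ac+b^{n-1}w^{j'}\prod_{v\in\mathfrak a}c_v^{g_v}\Bigr)-aM_{\mathfrak a}+R_{\mathfrak a}.
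$$
Use the bracket as a coordinate in place of $c$, apply (M2), and set $a=-1$. We obtain $V_{\mathfrak a}$ on $U_{\mathfrak a}$. The grading group is obtained from $L_{\mathfrak a}$ by adjoining $\vec c$ with the relation
$$
n\vec c=(m-j)\vec w-\sum_{v\in\mathfrak a}\bigl((n-1)k_v(\mathfrak a)-g_v\bigr)\vec c_v .
$$
So the category of $U^a$ is a sum of $n$ copies of $\mathcal B_{\mathfrak a}$. The twist by $\vec c$ permutes them cyclically. So does the twist by $\lambda$, since $q$ is prime to $n$. By (1), $n\lambda$ acts on each copy as
$$
\lambda_{\mathfrak a}=\vec u_{\mathfrak a}+\bigl(nA+q(m-j)\bigr)\vec w .
$$

The same operations on $U_o\setminus Z$ give $F\cong T_j^{\oplus n}\oplus T_{j'}$. The restriction from $U\setminus Z$ to $U_o\setminus Z$ becomes the sum of the functors $\rho$ of $\mathfrak a$ and $\mathfrak b$.

*Step 3: the collection.* By induction, choose one period $\mathsf P_{\mathfrak a}$ of a $\lambda_{\mathfrak a}$-periodic collection in the first copy of $\mathcal B_{\mathfrak a}$, and one period $\mathsf P_{\mathfrak b}$ of a $\lambda_{\mathfrak b}$-periodic collection in $\mathcal B_{\mathfrak b}$. The twists of $(\mathsf P_{\mathfrak a},\mathsf P_{\mathfrak b})$ by $k\lambda$, for $k\in\mathbb Z$ in increasing order, form a full exceptional collection on $U\setminus Z$. Restriction to $F$ is bijective on morphisms from earlier to later members.

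Put $N=\deg\lambda=nA+qm>0$. Lift $(\mathsf P_{\mathfrak a},\mathsf P_{\mathfrak b})$ to $\widetilde G_0$, and append full exceptional collections of $S_1,\dots,S_N$. Take this as $(E_1,\dots,E_\ell)$, and extend it by $E_{i+\ell}=E_i(\lambda)$. The $k$-th period lies in $\widetilde G_{kN},S_{kN+1},\dots,S_{(k+1)N}$.

By (3), there are no backward morphisms involving a member of some $S_d$. For $k\ge l$, morphisms from $\widetilde G_{kN}$ to $\widetilde G_{lN}$ can be computed on $U\setminus Z$. This follows from (W1) and the Mayer–Vietoris sequence for $U=U_o\cup(U\setminus Z)$. Hence $(E_i)$ is an exceptional collection. It generates the objects supported on $Z$ and the quotient by them, so it is full.

It remains to check condition 2 of Definition 4.1. Let $i\le i'$. Restriction to $U_o$ is bijective on $\mathrm{Hom}^*(E_i,E_{i'})$. If one of the two objects is supported on $Z$, this is excision. Otherwise it follows from the Mayer–Vietoris sequence and the first paragraph of this step. On $U_o$ the two objects lie in $\mathcal C_I$ and $\mathcal C_J$ with $\max I-\min J\le m$. So the further restriction to $T_m$ is bijective by (W1).

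*Step 4: the braid.* Let $\iota_d:F\cong G_d\to T_m$ be the resulting embedding, and put $\iota=\iota_0$. Define $\Pi_d\in B_m$ for $d\in\mathbb Z$ by $\Pi_0=1$ and $\Pi_d=\Pi_{d-1}\delta_{\rho S_d}$. For $\kappa\in\bar L$ put
$$
\gamma(\kappa)=\Pi_{\deg\kappa}\,\delta^{-r(\kappa)} .
$$
Since $S_d(\kappa)=S_{d+\deg\kappa}$, (B3) shows that $\gamma:\bar L\to B_m$ is a homomorphism. Since $T_m=\langle\iota F,\rho S_1,\dots,\rho S_n\rangle$, we have
$$
\gamma(\vec w)=\delta_{\iota F}^{-1},\qquad\gamma(\chi)=\delta^{-m}.
\tag{4}
$$

For exceptional $X\in F$, the object $\iota_dX$ is the mutation of $\iota_{d-1}X$ through $\rho S_d$, by (W2). Hence $\sigma_{\iota X}\Pi_d=\Pi_d\,\sigma_{\iota_dX}$. Also $\iota_{\deg\kappa}(X(\kappa))=(\iota X)(r(\kappa))$. Together with (B3), these give
$$
\gamma(\kappa)\,\sigma_{\iota X}\,\gamma(\kappa)^{-1}=\sigma_{\iota(X(\kappa))}.
\tag{5}
$$

Enclose each subpolygon of $\iota F$, and each remaining vertex, in a disc. This gives $n$ discs with $j$ points each, and one disc with $j'$ points if $j'>0$. By (5), $\gamma(\kappa)$ permutes the Dehn twists along their boundaries, and hence the discs up to isotopy.

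By (4) and $n\vec c=m\vec w-\chi$, the exterior braid of $\gamma(\vec w)$ is trivial, and that of $\gamma(\vec c)$ is an $n$-th root of the full twist. By (B5), the latter is conjugate to the rotation by $2\pi/n$. By (5), the discs of the summands $T_j$ are permuted cyclically, and the disc of $T_{j'}$ is fixed. We label the one-point discs accordingly.

The braid of our collection is $\beta=\pi_{\mathfrak a}\pi_{\mathfrak b}\,\gamma(\lambda)$. Here $\pi_{\mathfrak a}$ and $\pi_{\mathfrak b}$ are the products of the half twists of $\mathsf P_{\mathfrak a}$ and $\mathsf P_{\mathfrak b}$, each supported in one disc. So the exterior braid of $\beta$ is conjugate to the rotation by $2\pi q/n$.

On the stabilizer of the first $j$-point disc, let $p_{\mathfrak a}$ be the homomorphism to $B_j$ which deletes the other strands. Write $\delta_j$ for the rotation in $B_j$. By (4),
$$
p_{\mathfrak a}\gamma(\vec w)=\delta_j^{-1},\qquad p_{\mathfrak a}\gamma(\chi)=\delta_j^{-j}.
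$$
So $p_{\mathfrak a}\gamma$ kills $\vec a=\chi-j\vec w$. In $\bar L$ we have $n\lambda=r(\lambda_{\mathfrak a})\vec w-q\vec a$. Therefore
$$
p_{\mathfrak a}(\beta^n)=\pi_{\mathfrak a}\,\delta_j^{-r(\lambda_{\mathfrak a})}\in\mathrm{Br}(\mathfrak a).
$$

Define $p_{\mathfrak b}$ in the same way. Then $p_{\mathfrak b}\gamma$ kills $n\vec b=\chi-j'\vec w$. It also kills $\vec b$, because $B_{j'}$ is torsion-free. Since $\lambda=r(\lambda_{\mathfrak b})\vec w-q\vec b$ in $\bar L$, we get
$$
p_{\mathfrak b}(\beta)=\pi_{\mathfrak b}\,\delta_{j'}^{-r(\lambda_{\mathfrak b})}\in\mathrm{Br}(\mathfrak b).
$$
Hence $\beta\in\mathrm{Br}(\mathfrak t)$ by (B5). ∎

## 5. A full exceptional collection on the mirror

This section is devoted to Theorem 1.4. Let $\mathfrak t$ be a tree of $f$, put $\mathcal B=\mathcal B_{\mathfrak t}$, and take a $\vec u$-periodic collection from Proposition 4.2. Since $r(\vec u)=0$, its braid is the positive word $\sigma_{\rho E_1}\cdots\sigma_{\rho E_\ell}$.

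If $(\rho E_i,\rho E_{i+1})$ is an exceptional pair, then $\rho$ is fully faithful on $\langle E_i,E_{i+1}\rangle$. So each relation (B1) is realized by changing an exceptional pair in every period, and the result is again a periodic collection. Cyclic permutations of the word are realized by renumbering. By Lemma 3.1 and (B4), we may therefore assume that $(\rho E_1,\dots,\rho E_{m-1})$ is a full exceptional collection of $T_m$. The braid is then $\delta\sigma_{\rho E_m}\cdots\sigma_{\rho E_\ell}$.

Put $\mathcal P=\langle E_1,\dots,E_\ell\rangle$ and $\mathcal K=\mathcal P\cap\ker\rho$. For $i<m$ and $X\in\mathcal P$ we have $\mathrm{Hom}^*(E_i,X)=\mathrm{Hom}^*(\rho E_i,\rho X)$. So $\mathcal K$ is the right orthogonal of $E_1,\dots,E_{m-1}$ in $\mathcal P$, and
$$
\mathcal K\cong\langle E_m,\dots,E_\ell\rangle\cong\mathcal A(\rho E_m,\dots,\rho E_\ell).
$$
The second equivalence holds because $\rho$ is a quasi-isomorphism between the directed DG subcategories. It remains to show that
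$$
\mathrm{MF}(Y_{\mathfrak t},W_{\mathfrak t})\cong\mathcal K .
\tag{6}
$$

Let $\Phi$ be the twist by $\vec u-\chi$. Then
$$
\mathrm{Hom}^*(X,\Phi^kX')=0\qquad(X,X'\in\mathcal K,\ k\ne0).
\tag{7}
$$
For $k<0$ this is semiorthogonality. For $k>0$ it follows from condition 2 of Definition 4.1.

Introduce a variable $p$ of degree $\chi-\vec u$, and put
$$
\mathcal D=\mathrm{MF}(U\times\mathbb A^1,\ L,\ V+pu).
$$
By (M3), the category of $\{p\ne0\}$ is $\mathrm{MF}(Y_{\mathfrak t},W_{\mathfrak t})$. The inclusion $i$ of $\{p=0\}$ gives adjoint functors $i^*\dashv i_*\dashv i^!=\Phi^{-1}i^*[-1]$. For $M\in\mathcal D$ and $X\in\mathcal B$ there are triangles
$$
\Phi M\xrightarrow{\ p\ }M\to i_*i^*M,\qquad \Phi X[1]\to i^*i_*X\to X.
\tag{8}
$$
There is no critical point on $U^\circ\times\mathbb A^1$, so $\rho\,i^*=0$.

We need two finiteness statements.

**Lemma 5.1.** *For $M,M'\in\mathcal D$ one has $\mathrm{Hom}^*(M,\Phi^kM')=0$ for $k\gg0$.*

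*Proof.* Consider a critical point of $V+pu$. The $2\nu+1$ monomials of $V$ involve $3\nu+1$ variables, and $L/\chi$ has rank $\nu$. So their exponent vectors are linearly independent, and the same holds for $V+pu$. Hence all these monomials vanish at the point. We also have
$$
u=0,\qquad b_vc_v=M_{\mathfrak a(v)}\quad\text{for all }v.
$$
If $w\ne0$, these equations show, starting from the leaves, that all $b_v$ and $c_v$ are nonzero. This contradicts $u=0$, so $w=0$. In the same way, if all $c_v$ in a subtree $\mathfrak s\ne\emptyset$ are nonzero, then $M_{\mathfrak s}$ and all $b_v$ in $\mathfrak s$ vanish.

Suppose now that the point lies in $Z_v=(U_v\times\mathbb A^1)\cap\{c_v=0\}$. Then $b_{v'}=0$ for $v'\notin P(v)$. We claim that $c_{v'}=0$ for every ancestor $v'$ of $v$.

- If $v\in\mathfrak b(v')$, then $b_{v'}\ne0$ and $M_{\mathfrak a(v')}=0$, so $c_{v'}=0$.
- Suppose that $v\in\mathfrak a(v')$ and $c_{v'}\ne0$. Then $a_{v'}\ne0$, so $b_{v'}=0$. The derivative in $b_{v'}$ is $a_{v'}c_{v'}$ plus a multiple of $b_{v'}^{n'-1}M_{\mathfrak b(v')}$, where $n'$ is the first entry of $\mathfrak t(v')$. The second term vanishes, because either $n'\ge2$ or $\mathfrak b(v')\ne\emptyset$. This is a contradiction.

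By Lemma 3.3 and $d_v(\vec p)<0$, all variables of positive $d_v$-degree vanish at the critical points in $Z_v$.

Let $H$ be a finitely generated graded module on $U_v\times\mathbb A^1$ supported on the critical locus. By the above, the $d_v$-degrees of $H/c_vH$ and of the $c_v$-power torsion of $H$ are bounded above. The module $H[c_v^{-1}]/H$ is filtered by quotients of $c_v^{-k}(H/c_vH)$, and $d_v(\vec c_v)>0$. So the local cohomology of $H$ along $Z_v$ has $d_v$-degrees bounded above.

Order the nodes with parents first. Start from $U^\circ\times\mathbb A^1$ and add the charts $U_v\times\mathbb A^1$ one at a time; the new points at each stage form $Z_v$. By (M1), $\mathrm{Hom}^*(M,\Phi^kM')$ is thus built from subquotients of finitely many such local cohomology modules, taken in $d_v$-degree $k\,d_v(\vec u)$. Since $d_v(\vec u)>0$, these vanish for $k\gg0$. ∎

**Lemma 5.2.** *There are an object $Q\in\mathcal D$ and an integer $h$ with the following property. A composite of $h$ morphisms in $\mathcal D$ vanishes if each of them induces zero on $\mathrm{Hom}^*(\Phi^kQ,-)$ for all $k$. The same holds on $\{p\ne0\}$ for the restriction of $Q$.*

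*Proof.* Let $\mathcal Z\subset Y_{\mathfrak t}\times\mathbb A^1$ be the zero locus of $V+pu$. By Proposition 3.4 and [KV, Theorem 2.1], it has a finite flat cover by a quasi-projective scheme. Every object of $D^b(\operatorname{coh}\mathcal Z)$ is a summand of a push-forward from this cover. The bounded derived category of the cover has a strong generator [Ro, Theorem 7.38], and hence so does that of $\mathcal Z$.

The $L$-graded sheaves generate $D^b(\operatorname{coh}\mathcal Z)$ as a thick subcategory. This follows by noetherian induction on closed subsets invariant under the torus dual to $L$. Indeed, the smooth locus of such a subset is quasi-affine, so its $G$-equivariant derived category is generated by twists of the structure sheaf. We may therefore choose an $L$-graded strong generator $Q$.

In the singularity category of $\mathcal Z$, morphisms between objects $M,M'$ of $\mathcal D$ are given by $\bigoplus_k\mathrm{Hom}^{\mathrm{even}}(\Phi^kM,M')$. Both assertions now follow from the ghost lemma [Ro, Lemma 4.11]. ∎

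Let $\mathcal G\subset\mathcal D$ be the thick subcategory of objects $M$ with $i^*M\in\mathcal K$. We prove (6) by showing that both restrictions
$$
\mathcal K\longleftarrow\mathcal G\longrightarrow\mathrm{MF}(Y_{\mathfrak t},W_{\mathfrak t})
$$
are equivalences.

*Both functors are fully faithful.* For $M,M'\in\mathcal G$ put $H_k=\mathrm{Hom}^*(M,\Phi^kM')$. By (8) there is a long exact sequence
$$
\cdots\to H_{k+1}\xrightarrow{\ p\ }H_k\to\mathrm{Hom}^*(i^*M,\Phi^ki^*M')\to\cdots .
\tag{9}
$$
By (7), the map $p$ is bijective for $k\ne0$. Lemma 5.1 gives $H_1=0$, so $H_0=\mathrm{Hom}^*(i^*M,i^*M')$. Morphisms on $\{p\ne0\}$ are given by $\operatorname{colim}_{k\to-\infty}H_k$, which also equals $H_0$.

*The right-hand functor is essentially surjective.* Let $M\in\mathcal D$, with $i^*M\in\langle E_s,\dots,E_t\rangle$.

If $t>\ell$, let $X\to i^*M$ be the component in $\langle E_t\rangle$. Replace $M$ by the cone of the adjoint map $i_*\Phi^{-1}X[-1]\to M$. By (8), the new $i^*M$ lies in $\langle E_{\min(s,t-\ell)},\dots,E_{t-1}\rangle$. Repeating this, we reach $t\le\ell$.

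If $s<1$, let $i^*M\to X$ be the component in $\langle E_s\rangle$. Replace $M$ by the fibre of $M\to i_*X$. The new $i^*M$ lies in $\langle E_{s+1},\dots,E_{\max(t,s+\ell)}\rangle$.

Thus every object of $\mathcal D$ differs from an object of $\mathcal G$ by finitely many cones with objects $i_*X$. These vanish on $\{p\ne0\}$. Since $\mathcal G$ is idempotent complete, the assertion follows from (M1).

*The left-hand functor is essentially surjective.* The category $i^*\mathcal G\cong\mathrm{MF}(Y_{\mathfrak t},W_{\mathfrak t})$ has finite-dimensional total morphism spaces, since it lies in $\mathcal K$. Applying Lemma 5.2 to iterated cones of evaluation maps from $Q$ shows that it is strongly generated. Hence it is right admissible in $\mathcal K$ [BV, Theorem 1.3]. It suffices to show that any $K\in\mathcal K$ with $\mathrm{Hom}^*(i^*\mathcal G,K)=0$ is zero.

We construct objects $K_l\in\mathcal D$ for $l\ge1$ with
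$$
i^*K_l\cong K\oplus\Phi^lK[1].
$$
Put $K_1=i_*K$. Let $K_{l+1}$ be the fibre of the map $K_l\to i_*\Phi^lK[1]$ adjoint to the projection. The required isomorphisms follow from (7) and (8).

The object $K_l$ is built from objects $i_*\Phi^kK$. So $\mathrm{Hom}^*(\Phi^k\mathcal G,K_l)=0$ for all $k$, by (7) and the choice of $K$. The object $Q$ differs from an object of $\mathcal G$ by some number $h'$ of cones with objects $i_*X$, and $p$ acts by zero on each $i_*X$. Therefore $p^{h'}$ annihilates $\bigoplus_k\mathrm{Hom}^*(\Phi^kQ,K_l)$. By Lemma 5.2, $p^{hh'}\cdot\mathrm{id}_{K_l}=0$ for every $l$.

On the other hand, $\mathrm{Hom}^*(i^*K_l,\Phi^ki^*K_l)=0$ for $-l<k<0$. By the sequence (9) for $M=M'=K_l$, multiplication by $p^{l-1}$ is injective on $\mathrm{End}(K_l)$. Taking $l>hh'$ gives $K_l=0$, and hence $K=0$. This proves (6) and Theorem 1.4. ∎

## 6. Vanishing cycles

It remains to prove Theorem 1.5. The derived directed Fukaya category of an exact Lefschetz fibration is the derived partially wrapped Fukaya category of its total space, stopped at a fibre at infinity. Indeed, the thimbles generate the latter [GPS2], and their morphisms are computed in the fibre [Se2, §18].

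**Lemma 6.1.** *Suppose that two exact Lefschetz fibrations over the disc, with four-dimensional total spaces, induce open books on $S^3$ with isotopic oriented bindings. Then their derived directed Fukaya categories are equivalent.*

*Proof.* An oriented fibred link determines its open book. So the two boundaries are related by a contactomorphism which matches the pages, up to a deformation of Liouville hypersurfaces.

Every Weinstein filling of $S^3$ is deformation equivalent to the standard ball [CE, Chapter 16]. Every coorientation-preserving contactomorphism of the standard $S^3$ is contact isotopic to the identity [El]. Thus the two stopped Liouville manifolds are deformation equivalent. Grading and background data on the ball are unique. The assertion follows from the deformation invariance of partially wrapped Fukaya categories [GPS1, GPS2]. ∎

Let $\Sigma$ be the Seifert surface of $\delta\sigma_{E_1}\cdots\sigma_{E_\mu}$ made of $m$ parallel discs and one band for each half twist. The $m$ discs and the $m-1$ bands of $\delta$ form a disc $D$. The remaining bands are attached to $m$ intervals $I_1,\dots,I_m$, which lie in cyclic order on $\partial D$. In each interval, the feet of the bands appear in the order of the word.

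Let $\alpha_i\subset D$ be an arc joining the feet of the band of $E_i$. Let $C_i\subset\Sigma$ be the union of $\alpha_i$ and the core of that band.

The surface $\Sigma$ is obtained from $D$ by plumbing positive Hopf bands with cores $C_\mu,\dots,C_1$ ([Ru], [Ba, §5]). To see this, slide the bands of $D$ so that the word for $\delta$ ends in $\sigma_{E_1}$. The two adjacent copies of $\sigma_{E_1}$ then form a Hopf band with core $C_1$. Remove it and repeat.

The local picture is the same at every stage, so all Hopf bands are plumbed on the same side. The monodromy is therefore the product of the right-handed Dehn twists along the $C_i$ in monotone order. We fix the order of composing braids so that $(C_1,\dots,C_\mu)$ is the order of a distinguished basis.

The $C_i$ form a basis of $H_1(\Sigma)$. So we can choose a Liouville form and a line field on $\Sigma$ for which all of them are exact and graded. They are then the vanishing cycles of an exact Lefschetz fibration whose binding is the link of $f$. By Lemma 6.1, $\mathcal F(f)$ is the derived directed Fukaya category of $(C_1,\dots,C_\mu)$.

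All intersection points of the $C_i$ lie in $D$. No immersed polygon enters one of the added bands, because both sides of its core are adjacent to $\partial\Sigma$. Trivialize the spin structures over $D$. The directed Fukaya category of the $C_i$ then equals that of the arcs $\alpha_i$ in $D$.

Put a stop on $\partial D$ between each pair of consecutive intervals. The derived partially wrapped Fukaya category of $D$ is $D^b(A_{m-1})\cong T_m$, and its indecomposable objects are the arcs joining distinct intervals [HKK]. Two signs remain to be determined. Both depend only on orientation conventions, and not on $m$ or on the word, so each can be read from one example.

First, for $i<j$ the ends of $\alpha_i$ lie either always ahead of those of $\alpha_j$ in the wrapping direction, or always behind them. Take $m=2$ and $\mu=3$, so that the link is that of the $A_3$-singularity. The three arcs meet pairwise once and bound a triangle, which contributes to the composition only in the first case. In the second case the composition vanishes, and rescaling the morphism from $\alpha_1$ to $\alpha_3$ gives a nonzero class in $HH^1$. This is impossible for $D^b(A_3)$, so the first case holds.

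Consequently, for $i<j$, wrapping $\alpha_i$ creates no new intersections with $\alpha_j$. The natural $A_\infty$-functor from the directed Fukaya category of the arcs to the partially wrapped category is thus a quasi-isomorphism on $\hom(\alpha_i,\alpha_j)$. Hence
$$
\mathcal F(f)\cong\mathcal A(\alpha_1,\dots,\alpha_\mu).
$$

Second, the labelling of the objects of $T_m$ by pairs of intervals agrees with the labelling of Section 2 up to a rotation or a reflection of the polygon. For $m=2$ there is no difference. Take $m=3$ and let $(E_1,E_2)$ be a full exceptional collection. The closure of $\delta\sigma_{E_1}\sigma_{E_2}=\delta^2$ is the trefoil, so $\mathrm{Hom}^*(\alpha_1,\alpha_2)\ne0$. For the reflected chords this space would vanish. So the labellings differ by a rotation, which is induced by an autoequivalence of $T_m$.

We conclude that $\mathcal F(f)\cong\mathcal A(E_1,\dots,E_\mu)$. This proves Theorem 1.5, and with it Theorem 1.3. ∎
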